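\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\title{Ringel's conjecture for complete graphs of every large order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ringel's conjecture, now a theorem for large $n$, states that $K_{2n+1}$ decomposes into copies of any tree with $n$ edges. We extend this to all orders. If $N$ is large and $T$ is any tree with $n\le N/2$ edges, then $K_N$ contains $\lfloor\binom N2/n\rfloor$ edge-disjoint copies of $T$. Consequently, for large $N$, every $n$-edge tree decomposes $K_N$ if and only if $n$ divides $\binom N2$ and $N\geq 2n$.
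\end{abstract}

\section{Introduction}

A graph $G$ \emph{decomposes} into copies of $H$ if its edges can be partitioned into subgraphs isomorphic to $H$. By Wilson's theorem~\cite{Wilson}, a tree $T$ with $n$ edges decomposes $K_N$ whenever $n$ divides $\binom N2$ and $N$ is large enough in terms of $T$. How large must $N$ be?

Stars give a lower bound. In a decomposition of $K_N$ into stars, at most one vertex is not a centre. If the stars have $n$ edges, then $(N-1)n\le\binom N2$, and so $N\ge 2n$. For stars this condition and divisibility are also sufficient~\cite{Tarsi}. For general trees, Yuster~\cite{Yuster} showed that it is enough for $N$ to exceed a fixed power of $n$ (see also~\cite{KezdySnevily}).

The best known instance of the question is $N=2n+1$. Ringel~\cite{Ringel} conjectured in 1963 that every $n$-edge tree decomposes $K_{2n+1}$. For large $n$ this was proved by Montgomery, Pokrovskiy and Sudakov~\cite{MPS}, who found a cyclic decomposition, and by Keevash and Staden~\cite{KS}, who decomposed any dense quasirandom graph with $N$ vertices and $nN$ edges. By gluing copies of $T$ together, one can deduce the cases $N\equiv0,1\pmod{2n}$. Very general packing results are also known under degree restrictions. Joos, Kim, K\"uhn and Osthus~\cite{JKKO} treat trees of bounded degree, and Allen, B\"ottcher, Clemens, Hladk\'y, Piguet and Taraz~\cite{ABCHPT} allow degrees up to $cN/\log N$.

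We prove that the lower bound given by stars is the truth for all trees and all large $N$.

\begin{theorem}\label{main}
For every sufficiently large $N$ and every tree $T$ with $1\le n\le N/2$ edges, $K_N$ contains $\lfloor\binom N2/n\rfloor$ edge-disjoint copies of $T$.
\end{theorem}

\begin{corollary}
For every sufficiently large $N$ and every $n\geq 1$, the graph $K_N$ decomposes into copies of every tree with $n$ edges if and only if $n$ divides $\binom N2$ and $N\ge 2n$.
\end{corollary}

The new difficulty is a loss of symmetry. In Ringel's problem there is one copy of $T$ for each vertex, so each vertex can play each role in $T$ once. In general the number of copies is not a multiple of $N$. If $T$ has a vertex of linear degree, some vertices must then play that role more often than others, and this uses up a constant proportion of their edges. Thus we cannot rotate a single copy, and removing the surplus copies does not leave a quasirandom graph. We construct an uneven fractional decomposition which compensates for this, and round it to an exact one.

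Our proof builds on earlier work in several ways. As in~\cite{MPS}, we embed most of each tree using random sets of resources and finish according to the structure of the tree. We cut trees into a small core and bounded components much as Letzter, Pokrovskiy and Williams do~\cite{LPW}. We use the theorem of Keevash and Staden for trees with few leaves, and the main result of~\cite{MPS} when $N=2n$.

\section{Proof outline}\label{sec:outline}

Suppose that $N\ge 2n+1$, and write
\[
\binom N2=(rN+t)n+\ell,\qquad r\ge1,\quad 0\le t<N,\quad 0\le\ell<n .
\]
Let $T_1$ consist of $r$ copies of $T$ glued at one vertex, and let $T_2=T$. Then $n_1:=e(T_1)=rn$ satisfies $(N-1)/4\le n_1\le (N-1)/2$. Form $G$ from the complete graph on $\Z_N$ by deleting the edges $\{i,i+\lfloor N/3\rfloor\}$, $1\le i\le \ell$. It suffices to decompose $G$ into $N$ copies of $T_1$, the \emph{first layer}, and $t$ copies of $T_2$, the \emph{second layer}.

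Call the situation \emph{extremal} if $r=1$, $t\le N/1000$, and some vertex of $T$ is adjacent to at least $0.999n$ leaves. Here some vertices spend almost all of their edges on two copies of $T$, and we argue directly in Section~\ref{sec:extremal}.

\begin{lemma}\label{lem:extremal}
Theorem~\ref{main} holds in the extremal situation.
\end{lemma}

Otherwise we distinguish three cases. A \emph{leaf-parent} is a vertex adjacent to a leaf.
\begin{enumerate}[label=\Alph*]
\item $T_1$ has fewer than $\delta N$ leaves.
\item $T_1$ has at least $\delta N$ leaves and at most $\kappa N$ leaf-parents.
\item $T_1$ has more than $\kappa N$ leaf-parents.
\end{enumerate}

\begin{lemma}\label{lem:cases}
There are $\delta,\kappa>0$ such that, if $N$ is large and the situation is not extremal, then in each of Cases A, B and C the graph $G$ decomposes into $N$ copies of $T_1$ and $t$ copies of $T_2$.
\end{lemma}

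In Section~\ref{sec:embed} we embed everything except for some \emph{absorbing} leaves in the first layer. The cores are placed by rotation, and the components by a hypergraph matching which rounds a suitable random walk on $K_N$. In Section~\ref{sec:finish} we use up the remaining edges. If the absorbing leaves hang from vertices of very high degree, each copy will have kept half of $K_N$ free, and we finish with Galvin's theorem. Otherwise we finish with a sequence of random perfect matchings. In Case A we embed only the second layer, and show that what remains is quasirandom.

\begin{proof}[Proof of Theorem~\ref{main}]
If $N\ge2n+1$, apply Lemmas~\ref{lem:extremal} and~\ref{lem:cases}. If $N=2n$, delete a leaf from $T$. By~\cite[Theorem 2.1]{MPS}, the resulting tree has a copy on $\Z_{2n-1}$ whose $2n-1$ rotations decompose $K_{2n-1}$. Add a new vertex, and use it as the deleted leaf in every rotation.
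\end{proof}

\section{Preliminary results}

\subsection{Notation and probabilistic tools}

The \emph{length} $|z|$ of $z\in\Z_N$ is its cyclic distance from $0$, and the length of an edge $xy$ is $|x-y|$. Constants in $O(\cdot)$ and $\Theta(\cdot)$ are absolute, while those in $O_K(\cdot)$ may depend on all the constants chosen later. We omit inessential rounding.

An event is \emph{very likely} if it has probability $1-N^{-\omega(1)}$, and we freely intersect polynomially many such events. We use the inequalities of Chernoff, Azuma and McDiarmid, and the following standard martingale bound.

\begin{lemma}\label{lem:mart}
Let $X_1,X_2,\ldots\in[0,B]$ be revealed in turn, and suppose that the sum of their conditional expectations is always at most $\mu$. Then very likely $\sum X_i\le2\mu+B\log^2N$.
\end{lemma}

\subsection{Decompositions, matchings and orientations}

An $N$-vertex graph of density $p$ is \emph{$(\xi,s_0)$-typical} if every set $X$ of at most $s_0$ vertices has $((1\pm\xi)p)^{|X|}N$ common neighbours. The next theorem is phrased in~\cite{KS} for a given density. Its constants depend only on a lower bound for the density, which for us is $1/2$.

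\begin{theorem}[\cite{KS}]\label{thm:KS}
There are $s_0$ and $\xi>0$ such that, for large $N$, every $(\xi,s_0)$-typical graph with $N$ vertices, $mN$ edges and density at least $1/2$ decomposes into $N$ copies of any tree with $m$ edges.
\end{theorem}

\begin{theorem}[Galvin~\cite{Galvin}]\label{thm:Galvin}
If every edge of a bipartite multigraph with maximum degree $d$ has a list of $d$ colours, then there is a proper edge-colouring from these lists.
\end{theorem}

\begin{theorem}[Ehard, Glock and Joos~\cite{EGJ}]\label{thm:EGJ}
Let $k\ge2$, let $\zeta=1/(100k^2)$ and let $\Delta$ be large. Let $\cH$ be a $k$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1/2}$, and at most $\exp(\Delta^{\zeta^2})$ edges. Given at most $\exp(\Delta^{\zeta^2})$ non-negative functions $\omega$ on its edges, there is a matching $M$ with $\omega(M)=(1\pm\Delta^{-\zeta})\omega(E(\cH))/\Delta$ for each of them which satisfies $\omega(E(\cH))\ge\Delta^{3/2}\max_e\omega(e)$.
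\end{theorem}

\begin{corollary}\label{cor:EGJ}
Fix $k$ and $0<c<1/10$. Let $\cH$ have at most $N^k$ edges, each of size between $2$ and $k$, with weights $w(e)\geq 0$. Suppose that the edges containing any one vertex have total weight at most $1+o(1)$, and those containing any two vertices have total weight at most $N^{-c}$. Given at most $N^k$ functions $\omega:E(\cH)\to[0,k]$ with $\sum_ew(e)\omega(e)\le kN$, there is a matching $M$ with $\omega(M)=\sum_ew(e)\omega(e)+o(N)$ for each of them.
\end{corollary}

\begin{proof}
Keep each edge independently with probability $N^{c/2}w(e)$, and pad the edges with private vertices to make them the same size. Very likely all degrees are at most $(1+o(1))N^{c/2}$, all codegrees are at most $\log^2N$, and each $\omega$ has total $N^{c/2}(\sum_ew(e)\omega(e)+o(N))$. Apply Theorem~\ref{thm:EGJ}. If some $\omega$ fails the last condition there, then both sides of the required estimate are $o(N)$.
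\end{proof}

A \emph{fractional orientation} splits each edge into two directed edges with weights summing to $1$.

\begin{lemma}\label{lem:orient}
Suppose that $H$ has a fractional orientation with all weights at least $\eta$, and that at least $D|X|$ edges leave every set $X$ of at most half of the vertices. Let $d_x$, $x\in V(H)$, be integers with sum $e(H)$, each within $\eta D$ of the total weight leaving $x$. Then $H$ has an orientation with out-degrees $d_x$.
\end{lemma}

\begin{proof}
By Hakimi's theorem~\cite{Hakimi}, it suffices that $\sum_{x\in X}d_x\ge e(H[X])$ for all $X$. The out-weights of the vertices in $X$ sum to at least $e(H[X])+\eta D\min(|X|,|V(H)\setminus X|)$. The differences between the $d_x$ and the out-weights sum to zero, so their sum over $X$ is at most the last term in absolute value.
\end{proof}

\subsection{Structure of trees}

A set of vertices in a rooted tree is \emph{closed} if it contains the lowest common ancestor of any two of its members. Taking the closure at most doubles the size of a set. If $S$ is closed, then at most one vertex of $S$ has its parent in any given component of $T-S$. The \emph{top} of a component is its vertex nearest the root. The parent of the top is the \emph{parent} of the component.

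\begin{lemma}\label{lem:split}
Let $N$ be large in terms of $K$, let $T$ be a rooted tree with at most $N$ vertices, and let $Z$ be a set of at most $N/K$ vertices. There is a closed set $S$ containing $Z$ and the root, all of whose other vertices have children, such that $|S|\le10N/K$ and every component of $T-S$ has at most $K$ vertices and no child of its top in $S$.
\end{lemma}

\begin{proof}
Repeatedly select a lowest vertex whose subtree has more than $K$ vertices, and delete that subtree. At most $N/K$ vertices are selected. Add $Z$ and the root, and take the closure. Finally, add every top which has a child in the set. This at most doubles the size and keeps the set closed, and the new components have no child in the set.
\end{proof}

We also use the following observation.
\begin{itemize}
\item[($\dagger$)] Suppose that some vertices of a forest with at most $k$ vertices have distinct integer labels, giving distinct absolute differences on edges. If $v$ has at most two labelled neighbours, then all but fewer than $5k$ choices of a label for $v$ preserve this.
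\end{itemize}

\section{Embedding all but the absorbing leaves}\label{sec:embed}

In this section and the next, the situation is not extremal. In Cases A and B choose
\[
1/N\ll1/K\ll\rho\ll\eps\ll\beta\ll\delta\ll\xi,1/s_0,
\]
and define $\kappa=1/K$. In Case C keep this $\kappa$, and choose new constants with $1/N\ll1/K\ll\rho\ll\eps\ll\beta\ll\kappa$. In Case A, replace $T_1$ throughout this section by a star with $n_1$ edges.

\subsection{Placing the cores}

Root $T_1$ at a non-leaf and $T_2$ anywhere. Lemma~\ref{lem:split} gives \emph{cores} $S_1\subseteq V(T_1)$ and $S_2\subseteq V(T_2)$. We include in $S_1$ all the leaf-parents in Case B, and $\sqrt N$ of them in Case C. Let $S=S_1\cup S_2$. A \emph{component} will always mean a component of $T_1-S_1$ or $T_2-S_2$.

Call $u\in S$ \emph{heavy} if it has at least $N^{1-a}$ children outside $S$, and \emph{light} if it has at most $N^{1-20a}$. By the pigeonhole principle, we can choose $a\in\{10^{-3}20^{-j}:0\le j\le K^2\}$ so that the other vertices of $S$ have at most $N/K^2$ such children in total. Let $S^*\subseteq S$ be the closure of the set of heavy vertices, so that $|S^*|\le2N^a$. Put
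\[
g=100N^a,\qquad b=N^{2a}.
\]
A component is \emph{deferred} if it has a child in $S^*$, or if its parent is neither heavy nor a light vertex outside $S^*$. The deferred components have at most $2N/K$ vertices in total.

In Case B every leaf of $T_1$ is a component. So at least $\delta N/3$ leaves have heavy parents (\emph{Case B1}), or at least $\delta N/3$ have light parents outside $S^*$ (\emph{Case B2}). We now select disjoint sets of \emph{short} leaves $\ell_1,\ldots,\ell_{2b}$ and of $d$ \emph{absorbing} leaves in $T_1$.
\begin{itemize}
\item In Case A there are no short leaves, and all $d=n_1$ leaves are absorbing. In the other cases $d=\beta N$.
\item In Case B1 the short leaves share a heavy parent $u_0$, and the absorbing leaves have heavy parents.
\item In Cases B2 and C the short leaves have distinct parents in $S_1\setminus S^*$. In Case B2 the absorbing leaves have other parents, which are light and outside $S^*$. In Case C they have distinct parents, which lie in non-deferred components.
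\end{itemize}
In Cases A and B1 let $s=10^4N/K$ and $L=2s$. In Cases B2 and C let $s=N/10$ and $L=2b$. Starting from $L+1$, divide the lengths into consecutive intervals of size $b$, called \emph{classes}, taking as many as fit below $N/2-b$.

Each copy $\tau$ has a \emph{base} $i_\tau$, and its core vertex $u$ will be placed at $i_\tau+f(u)$ for some \emph{offset} $f(u)$. The first layer has one copy with each base in $\Z_N$. For the second layer we choose the bases so that
\begin{equation}\label{eq:spread}
\parbox{0.85\textwidth}{the second-layer core vertices placed at any one vertex have at most $(1/2-1/4000)N$ children in total.}
\end{equation}
If $r\ge2$ or $t>N/1000$, then $n\le(1/2-1/4000)N$ and any $t$ distinct bases will do. Otherwise, as the situation is not extremal, no vertex of $T$ has more than $0.9995n$ children. We can then split $S_2$ into two parts, each having at most $0.9995n$ children. We use the bases $0,2,\ldots,2t-2$, and require even offsets on one part and odd offsets on the other.

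Using ($\dagger$), we choose distinct offsets with distinct differences on the edges of $T_1[S_1]\cup T_2[S_2]$. First give $S^*$ offsets in $[0,g]$, starting with $f(u_0)=0$ in Case B1. Then take the rest of $S$ from the roots downwards, so that each vertex has at most two neighbours with offsets. Give each vertex a uniformly random valid offset in $[s/2,s]$. The leaf $\ell_c$ with parent $u$ receives the offset $f(u)-c$, and when choosing $f(u)$ we also require that this is new. There are always at least $s/8$ choices.

Let $\Phi\subseteq\Z_N$ consist of all the offsets, together with the residues whose length lies in no class or within $g$ of an end of its class. Then $|\Phi|=O(N/K)$. An absorbing leaf of a copy is \emph{at} $x$ if its parent is placed at $x$.

\begin{lemma}\label{lem:offsets}
In Case B2, let $d_u$ be the number of absorbing leaves with parent $u$. The offsets can be chosen so that the following hold.
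\begin{enumerate}[label=(\roman*)]
\item For each $z\ne0$, the sum of $d_u$ over those $u$ with $f(u)+z\in\Phi$ is at most $\rho N$.
\item Let $X\subseteq\Z_N$ with $|X|\le\beta^{2/3}N$. The copies with more than $\sqrt\beta d$ absorbing leaves at vertices of $X$ have together only $o(d|X|)$ such leaves.
\end{enumerate}
\end{lemma}

\begin{proof}
Each random offset takes any value with conditional probability $O(1/N)$. Fix $z\neq 0$, and track the sum in (i) as the offsets are revealed. Choosing $f(v)$ increases it by at most $3N^{1-20a}$, and in expectation by $O(d_v/K+d/N)$. These expectations sum to $O(N/K)$, so Lemma~\ref{lem:mart} gives (i).

For (ii), let $\nu$ be the measure with mass $d_u/d$ at $f(u)$. Let $\nu_1$ be the corresponding weighted sum of the conditional distributions of the $f(u)$. Then $\nu_1=O(1/N)$ pointwise. By Azuma's inequality, very likely all Fourier coefficients of $\nu_2=\nu-\nu_1$ are $o(1)$. The copy with base $i$ has $d\,\nu(X-i)$ absorbing leaves at $X$. We have $\nu_1(X-i)\le\sqrt\beta/2$, and $\sum_i\nu_2(X-i)^2=o(|X|)$ by Parseval's identity. If $\nu(X-i)>\sqrt\beta$, then $\nu(X-i)\le4\nu_2(X-i)^2/\sqrt\beta$. Summing over these $i$ gives (ii).
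\end{proof}

Embed all the cores. They are edge-disjoint and lie in $G$. Embed each short leaf at its offset, unless the edge it needs is used by a core, in which case that leaf of that copy is deferred. Outside Case A, every edge of length at most $2b$ is now used.

A \emph{place} is a pair $(\tau,y)$ of a copy and a vertex, and its length is $|y-i_\tau|$. It is \emph{forbidden} if $y-i_\tau\in\Phi$. A pair $xy$ is \emph{forbidden} if it is not an unused edge of $G$, or if its length lies in no class. Each vertex is in $O(N/K)$ forbidden pairs.

\subsection{A fractional decomposition}

A \emph{task} is a non-deferred component in a particular copy, with any short and absorbing leaves deleted, provided that this leaves some vertex. A vertex of a copy is \emph{active} if it lies in a task or is an absorbing leaf.

Given a stochastic matrix $P$ on $\Z_N$, the \emph{ideal process} maps the active vertices from the top down. A vertex whose parent is at $x$ goes to $y$ with probability $P(x,y)$. The \emph{ideal load} of $(x,y)$ is the expected number of active vertices which go to $y$ with their parent at $x$.

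\begin{lemma}\label{lem:frac}
There is a matrix $P$ with
\[
\frac1{5000N}\le P(x,y)\le\frac{1+O(1/K)}{2n_1}
\]
such that, for all $x,y$, the ideal loads of $(x,y)$ and $(y,x)$ sum to $1-O(1/K)$. In Case A, we also have $P(x,y)=(1+O(\delta))/N$.
\end{lemma}

\begin{proof}
Let $m(v)$ be the number of active children of $v$. Let $Na_x$ be the sum of $m(u)$ over the core vertices placed at $x$, and let $\bar a$ be the mean of the $a_x$. Let $N^2\mu$ be the sum of $m(v)$ over the non-core vertices of all copies. Then $\bar o:=\bar a+\mu=1/2-O(1/K)$. For $\Lambda\in[0,3]$ put
\[
z_x=\frac{a_x-\bar a}{1+\Lambda},\qquad o_x=\bar o+z_x,\qquad P(x,y)=\frac{\bar o+z_x-z_y}{No_x}=\frac1N\Big(1-\frac{z_y}{o_x}\Big).
\]
The rows of $P$ sum to $1$. The first layer contributes equally to all the $a_x$, so \eqref{eq:spread} gives the lower bound on $P$. Let $m_1N=n_1-O(N/K)$ be the number of active vertices in $T_1$. The contribution of the second layer to $\bar a$ is at most $\bar o-m_1$, so $z_y\ge m_1-\bar o$ for all $y$. Hence $o_x\ge m_1\ge1/5$ and $P(x,y)\le\bar o/(m_1N)$, which is the upper bound.

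An active vertex $v$ goes to $y$ with probability $(1-\lambda_vz_y)/N$, where $\lambda_v\in[0,5]$ is the expectation of $1/o_x$ at the position $x$ of its parent. The number $N^{-2}\sum_vm(v)\lambda_v$ lies in $[0,3]$ and depends continuously on $\Lambda$, so we can choose $\Lambda$ equal to it. The expected number of active vertices whose parent is at $x$ is then $N(a_x+\mu-\Lambda z_x)=No_x$. Therefore $(x,y)$ has ideal load $\bar o+z_x-z_y$, and the two loads sum to $2\bar o$.

In Case A the tree $T_2$ has fewer than $\delta N$ leaves, so the degrees in $S_2$ sum to at most $2|S_2|+\delta N$. Thus $z_x=O(\delta)$.
\end{proof}

Let $\alpha_x$ be the expected number of absorbing leaves at $x$ in the ideal process, and let $\alpha(x,y)=\alpha_xP(x,y)$. Then $\alpha_x=\Theta(d)$, and $\alpha_x=d$ outside Case C. If a heavy vertex $h$ of some copy is placed at $x$ and is the parent of $m'(h)$ tasks, it contributes $m'(h)P(x,y)$ to the ideal load of $(x,y)$. Let $\gamma(xy)$ be what remains of the ideal loads of $(x,y)$ and $(y,x)$ after subtracting these contributions and $\alpha(x,y)+\alpha(y,x)$.

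We now modify the process on each task. When mapping a vertex, condition on its place not being forbidden, and on its edges to its parent and to any child in the core not being forbidden. Call an outcome $e$ a \emph{placement}, and let $w(e)$ be its probability. Each step excludes $O(N/K)$ choices. Hence
\begin{equation}\label{eq:star}
\text{any $j$ given vertices of a task take given positions with probability at most $(C/N)^j$,}
\end{equation}
for an absolute constant $C$.

The \emph{resources} of a placement are its edges, including those to the core, and its places. However, we omit the place of the top if the parent is heavy. By the definition of $\Phi$, this omitted place has length in the same class as the edge above it. A placement is \emph{proper} if its resources have lengths in distinct classes, in which case it is injective. Let $\cH$ be the hypergraph with one edge for each proper placement, consisting of its task and its resources.

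\begin{lemma}\label{lem:loads}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item The placements using $xy$ as the edge from a heavy parent $h$ at $x$ have total weight at most $(1+O(1/K))m'(h)P(x,y)$. Those using $xy$ in any other way have total weight at most $\gamma(xy)+O(1/K)$.
\item The proper placements of each task have total weight $1-o(1)$. For each $x$, the weighted number of edges at $x$ in proper placements is at least $\sum_y(1-\alpha(x,y)-\alpha(y,x))-O(N/K)$. In Case C, they put a weighted number $\alpha_x+O(N/K)$ of absorbing leaves at $x$.
\item Let $z\in V(\cH)$ and let $c$ be a length. The edges of $\cH$ containing $z$ and another resource of length $c$ have total weight $O_K(N^{-20a})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conditioning changes each step by $O(1/K)$ in total variation. As $P\ge1/(5000N)$, each step of the ideal process contracts total variation distance by a factor $1-1/5000$. So the distribution of each vertex is within $O(1/K)$ of the ideal one, whatever its depth. Applying one more step, each vertex goes to any $x$ with probability at most $1+O(1/K)$ times the ideal probability. This gives (i), since only $O(N/K)$ core vertices are placed at any vertex, so the edges to children in the core contribute $O(1/K)$.

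The matching lower bound on the probability that $v$ goes to $x$ holds unless the place at $x$ is forbidden, or $x$ forms a forbidden pair with a core neighbour of $v$. For each vertex $v$ of $T_1$ or $T_2$, this excludes $O(N/K)$ copies.

Now consider two resources of a placement. If one depends on a vertex on which the other does not, then by \eqref{eq:star} they lie in the same class with probability $O(b/N)$. Otherwise they are the place of a vertex and its edge to a core vertex with offset in $[s/2,s]$, and only $O(b)$ positions put them in the same class. The same bounds hold conditional on a given vertex going to $x$, except in $O(b)$ copies. This proves (ii).

For (iii), if the second resource depends on a vertex whose position is not fixed by $z$, then \eqref{eq:star} bounds the total weight by $O_K(1/N)$. Two possibilities remain. The first is that $z$ is an edge inside the task, and the second resource is a place or an edge to the core at one of its ends. Then $c$ leaves $O(1)$ copies for each component, and the weight is again $O_K(1/N)$. The second is that the two resources are the place of a vertex and its edge to a core vertex $u$. Then $z$ and $c$ leave $O(1)$ choices for the copy and for $u$. As $u$ is not a heavy parent, there are $O(N^{1-20a})$ relevant tasks, each contributing $O(1/N)$.
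\end{proof}

\subsection{Assigning random roles}

We next assign roles to the non-forbidden edges and places, independently for different classes. Let $\pi=(1-\rho-\eps)/2$. Each class is
\begin{itemize}
\item \emph{ordinary} with sign $\sigma$, with probability $\pi$ for each $\sigma\in\{+,-\}$,
\item \emph{reserved} with sign $\sigma$, with probability $\rho/2$ for each $\sigma$, or
\item \emph{flexible}, with probability $\eps$.
\end{itemize}
A first-layer place $(\tau,i_\tau+\sigma c)$ is \emph{protected} if the class of $c$ is flexible or has sign $\sigma$. This has probability $(1+\eps)/2$. All edges and unprotected places in reserved classes are \emph{reserved}.

In the other classes, we link some edges with places for use by heavy vertices. For a heavy vertex $h$ placed at $x$, let
\[
\theta(h,y)=(1+\rho)m'(h)P(x,y)+N^{-2a}.
\]
Fix an edge of length $c$. For a sign $\sigma$, name its ends $x$ and $y=x+\sigma c$. Let $U_\sigma$ be the sum of $\theta(h,x)$ over the first-layer heavy vertices $h$ at $y$. Let $V$ be the sum of the corresponding values over the second-layer heavy vertices at both ends. Put
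\[
q_\sigma=U_\sigma+\alpha(x,y)-5\rho,\qquad R_\sigma=1-2q_\sigma,\qquad R=(R_++R_-)/2.
\]
The upper bound on $P$ gives $q_\sigma\le1/2-4\rho$. In Case C this uses that $\alpha(x,y)=O(\beta)$ and that the heavy vertices of $T_1$ have at most $n_1-\kappa N/2$ children. Thus $8\rho\le R_\sigma\le1$. Lemma~\ref{lem:frac} also gives
\begin{equation}\label{eq:R}
(1-\rho)R\ge V+\gamma(xy)+7\rho.
\end{equation}

A \emph{link} for a heavy vertex $h$ of $\tau$ pairs an edge from the position of $h$ to some $v$ with the place $(\tau,v)$, neither being forbidden. Given the type of the class, we want the following probabilities, where $\theta=\theta(h,v)$.
\begin{center}
\begin{tabular}{l|c|c|c}
class & first-layer link & second-layer link & edge is \emph{spare}\\ \hline
ordinary, sign $\sigma$ & $\theta/\pi$ if counted in $U_\sigma$, else $0$ & $\theta R_\sigma/((1-\rho)R)$ & $2q_\sigma-U_\sigma/\pi$\\
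flexible & $0$ & $\theta/(1-\rho)$ & $q_++q_-$
\end{tabular}
\end{center}
The last column is non-negative because $\eps\ll\beta$. By \eqref{eq:R}, the link probabilities and the spare probability at any edge sum to at most $1$. No link uses a protected place.

The link probabilities at any place also sum to at most $1$. In the first layer, the tasks of a copy have at most $n_1-d$ vertices, so the sum is at most $(1/2-\beta+\rho)/\pi<1$. In the second layer, $R_\sigma/R\le2/(1+8\rho)$, so the sum is at most $(1+2\rho)/((1+8\rho)(1-\rho))<1$.

Thus the link probabilities form a fractional matching in a bipartite graph, which is a convex combination of matchings. Choose a random matching of links with these marginals. Give every pair of vertices an independent uniform number in $[0,1]$. Declare an unlinked edge spare if its number is below the threshold which yields the probability in the table. All edges and places that still have no role are \emph{generic}.

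Averaging over the type of the class, we obtain the following.
\begin{enumerate}[label={\bfseries R\arabic*}]
\item\label{R1} Each link is chosen with probability exactly $\theta(h,v)$.
\item\label{R2} An edge $xy$ is generic with probability at least $\gamma(xy)+\rho$.
\item\label{R3} The probability that a place is generic exceeds the weight of the placements having it as a resource by at least $\rho$.
\end{enumerate}
Here \ref{R2} follows from \eqref{eq:R}. For \ref{R3}, the link probabilities and this weight together come to at most $1/2-\beta+\rho$ in the first layer, and $1/2+\rho$ in the second. The probability of being neither protected nor reserved is $\pi$ and $1-\rho$ respectively.

Let $F$ be the graph of spare edges, and $F_0$ its part in flexible classes. Direct each edge of $F-F_0$ from $x$ to $x+\sigma c$, where $\sigma$ is the sign of its class. Give each edge of $F_0$ weight $q_\sigma/(q_++q_-)$ in direction $\sigma$. The expected weight on the arc from $x$ to $y$ is $(1-\rho)q_\sigma-U_\sigma=\alpha(x,y)+O(\rho)$.

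If $|x-x'|>2b$, then $|y-x|$ and $|y-x'|$ lie in the same class for only $O(b)$ vertices $y$. Each class affects $O(b)$ edges at a vertex and $O(b)$ places of a copy. So, by McDiarmid's inequality, the following are very likely.
\begin{enumerate}[label={\bfseries F\arabic*}]
\item\label{F1} Each $x$ has out-weight $\alpha_x+O(\rho N)$ and degree $\sum_y(\alpha(x,y)+\alpha(y,x))+O(\rho N)$ in $F$.
\item\label{F2} $F_0$ has maximum degree at most $2\eps N$. Any two vertices at distance more than $2b$ have at least $\eps^3N$ common neighbours in $F_0$.
\item\label{F3} For all $\tau,x,x'$, there are at least $\rho^3N/4$ vertices $y$ with $(\tau,y)$, $xy$ and $x'y$ all reserved.
\item\label{F4} In Cases B2 and C, any two vertices at distance more than $2b$ have $O(\beta^2N)$ common neighbours in $F$. If $\tau$ is in the first layer and $|x-i_\tau|>2b$, then $(\tau,y)$ is protected for $\alpha_x/2+O(\eps N)$ out-neighbours $y$ of $x$ in $F-F_0$.
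\end{enumerate}

\subsection{Embedding the components}

An absorbing leaf is \emph{open} if it has not been embedded. An open leaf of $\tau$ \emph{accepts} $y$ if $(\tau,y)$ is protected.

\begin{lemma}\label{lem:embed}
For a very likely choice of roles, we can complete the embedding, edge-disjointly and apart from some absorbing leaves, using no spare edge and no protected or further forbidden place. Moreover, if $H$ is the graph of unused edges and $d_x$ is the number of open leaves at $x$, then the following hold.
\begin{enumerate}[label={\bfseries E\arabic*}]
\item\label{E1} $H-F$ has maximum degree $O(\rho N)$, and $d_x=\alpha_x+O(\rho N)$. Outside Case C, all absorbing leaves are open.
\item\label{E2} In Cases B2 and C, let $x,y,y'$ be at pairwise distances more than $2b$. Of the open leaves at $x$, a proportion $1/2+O(\eps)$ accept $y$, and a proportion $1/4+O(\eps)$ accept both $y$ and $y'$.
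\item\label{E3} In Case C, if $(\tau,y)$ is protected, then $O(\beta^2N)$ open leaves of $\tau$ are at neighbours of $y$ in $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a proper placement \emph{usable} if all its resources are generic, except that an edge from a heavy parent must instead be linked to the place of the top. As the resources lie in distinct classes, the probability $p(e)$ of this is a product, and $1/p(e)=O_K(N^{2a})$. Let $w'(e)=w(e)/p(e)$ if $e$ is usable, and $w'(e)=0$ otherwise. Then $w'(e)$ has mean $w(e)$.

\smallskip\noindent\emph{Degrees and codegrees.}
Fix $z\in V(\cH)$ and, if $z$ is a resource, condition on the outcome in its class. The expected $w'$-weight at $z$ is then at most $1$, by Lemma~\ref{lem:loads}(i) and \ref{R1}--\ref{R3}. By Lemma~\ref{lem:loads}(iii), changing the outcome in another class changes this weight by $O_K(bN^{-20a}N^{2a})=O_K(N^{-16a})$. These bounds sum to $O_K(N^{2a})$ over all classes. By McDiarmid's inequality, very likely every vertex has $w'$-weight at most $1+o(1)$. Lemma~\ref{lem:loads}(iii) also shows that the edges containing any two vertices have $w'$-weight at most $N^{-a}$.

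\smallskip\noindent\emph{Test functions.}
We apply Corollary~\ref{cor:EGJ} with functions counting the following in a placement.
\begin{enumerate}[label=(\arabic*)]
\item For each $\tau$, the vertices of $\tau$.
\item For each $x$, the edges at $x$, and separately the edges from a core parent at $x$.
\item In Case C, for all $x,y,y'$, the absorbing leaves at $x$, those which accept $y$, and those which accept both $y$ and $y'$.
\item In Case C, for each non-forbidden place $(\tau,y)$, the absorbing leaves of $\tau$ at neighbours of $y$ in $F$.
\end{enumerate}
For each such $\omega$, \eqref{eq:star} shows that one class affects relevant placements of total $w$-weight $O_K(b)$. It therefore changes $\sum_ew'(e)\omega(e)$ by $O_K(N^{4a})$, and this sum is very likely within $o(N)$ of its mean.

When $\omega$ does not depend on the roles, the mean is $\sum_ew(e)\omega(e)$. Consider (3), with $x,y,y'$ as in \ref{E2}. The copies for which $y$ or $y'$ is forbidden contribute $O(N/K)$. In the remaining terms, protection of $(\tau,y)$ and $(\tau,y')$ is independent of each other and of usability, unless two of the classes involved coincide. Such coincidences have total weight $o(N)$. Indeed, as in Lemma~\ref{lem:loads}(ii), each requires a further vertex to lie in a set of size $O(b)$, or the base to lie in such a set, or the task to be adjacent to a core vertex whose offset is within $b$ of $x-y$ or $x-y'$. There are $O(b)$ such core vertices and none is heavy. Hence the three means in (3) are $\alpha_x$, $\alpha_x/2$ and $\alpha_x/4$, with relative error $O(\eps)$.

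The same argument applies to (4), where the exceptional core vertices are those placed within $b$ of $y$. As each edge is spare with probability $O(\beta)$, the mean in (4) is $O(\beta d)$.

Corollary~\ref{cor:EGJ} now gives a matching of usable placements, and we embed its tasks accordingly. The omitted places cause no collisions, since each is non-generic and is linked to only one edge.

\smallskip\noindent\emph{Completion.}
It remains to embed the deferred vertices, the unmatched tasks, and any absorbing leaves attached to non-core vertices of those tasks. By (1), (2) and Lemma~\ref{lem:loads}(ii), each copy has $O(N/K)$ such vertices, and they have $O(N/K)$ edges to the core vertices placed at any one vertex.

Embed them from the top down, using reserved edges and places. Each has at most two embedded neighbours when it is considered. Avoid any vertex which has already received, in this stage, vertices whose degrees sum to at least $N/\sqrt K$. Only $O(N/\sqrt K)$ vertices are ever avoided in this way, and each vertex is in at most $2N/\sqrt K$ used reserved edges. Thus \ref{F3} always leaves a choice.

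Property \ref{E1} follows from \ref{F1}, Lemma~\ref{lem:loads}(ii), and (2) and (3). In Case C, \ref{E2} follows from (3). Property \ref{E3} follows from (4) and \ref{E1}, as the absorbing leaves have distinct parents. In Case B2, a leaf at $x$ with parent $u$ accepts $y$ according to the role of the offset $f(u)+y-x$. Lemma~\ref{lem:offsets}(i) bounds the number of leaves for which this is forbidden, and each class affects $O(bN^{1-20a})$ leaves at $x$. So McDiarmid's inequality gives \ref{E2} here too.
\end{proof}

\section{Finishing the decomposition}\label{sec:finish}

We now prove Lemma~\ref{lem:cases}, starting from the embedding in Lemma~\ref{lem:embed}. Note that $\sum_xd_x=e(H)$.

\subsection{Case A}

Here the embedded edges are exactly those of the $t$ copies of $T_2$. So $H$ has $n_1N$ edges and density $p=2n_1/(N-1)\ge1/2$. By Lemma~\ref{lem:frac}, $\alpha(x,y)=p/2+O(\delta)$, and every edge is linked with probability $O(\delta)$. Hence all the thresholds used to select spare edges are $p+O(\delta)$.

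Let $G_p$ be the binomial random graph formed by the pairs whose uniform number is at most $p$. Very likely, $G_p$ and $F$ differ in $O(\delta N)$ edges at each vertex, and every set of $j\le s_0$ vertices has $(p^j+o(1))N$ common neighbours in $G_p$. By \ref{E1}, and as $\delta\ll\xi,1/s_0$, the graph $H$ is $(\xi,s_0)$-typical. Theorem~\ref{thm:KS} decomposes it into $N$ copies of the original tree $T_1$.

\subsection{Orienting the remaining edges}

In the other cases, all edges of $H$ have length more than $2b$. Direct each edge whose class has a sign according to that sign. In Case B1, direct an edge of length $c$ from $x$ to $x+c$ if $2b<c\le3b$, and from $x$ to $x-c$ if $3b<c\le L$. Direct all other edges outside $F_0$ arbitrarily.

By \ref{F2}, counting paths of length two shows that at least $\eps^3N|X|/10$ edges of $F_0$ leave each set $X$ with $|X|\le N/2$. The weights on $F_0$ are all at least $\eps$. By \ref{F1} and \ref{E1}, the total weight now leaving $x$ is $d_x+O(\rho N)$. As $\rho\ll\eps$, Lemma~\ref{lem:orient} lets us orient $F_0$ so that every $x$ has out-degree exactly $d_x$ in $H$.

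It remains to match the open leaves at each $x$ with its out-neighbourhood $N^+(x)$, so that every copy is embedded injectively.

\subsection{Case B1}

Suppose that $\tau$ has an open leaf at $x$, and that $y\in N^+(x)$. We claim that $\tau$ does not use $y$. The parent of the leaf is heavy, so $x-i_\tau\in[0,g]$. If $(\tau,y)$ is not forbidden, then it lies in the same class as $xy$ and on the same side, so it is protected. If it is forbidden, then it can be used only if $y-i_\tau$ is an offset. All offsets lie in $[-2b,g]\cup[s/2,s]$. Our directions for the lengths in $(2b,L]$ keep $y-i_\tau$ out of this set, and longer edges cannot reach it. This proves the claim.

Form a bipartite multigraph between $\Z_N$ and the first-layer copies, with an edge $x\tau$ for each open leaf of $\tau$ at $x$. It is $d$-regular. Give each edge at $x$ the list $N^+(x)$, which has size $d$, and apply Theorem~\ref{thm:Galvin}. Embed each open leaf at its colour. The colours at $x$ are distinct, so each edge of $H$ is used once. The colours at $\tau$ are distinct, so each copy is embedded injectively.

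\subsection{Cases B2 and C}

Here $d_x=\Theta(\beta N)$, the graph $H$ has maximum degree $O(\beta N)$, and each copy has at most $N^{1-20a}$ open leaves at any vertex. Let $\Gamma_x$ be the bipartite graph joining each open leaf at $x$ to the vertices in $N^+(x)$ that it accepts.

\begin{claim}\label{cl:Hall}
If at most $d_x/500$ edges are deleted at each vertex of $\Gamma_x$, then what remains contains $d_x/100$ edge-disjoint perfect matchings.
\end{claim}

\begin{proof}
By \ref{E1}, \ref{E2}, \ref{F2} and \ref{F4}, $\Gamma_x$ has minimum degree at least $d_x/3$. Let $Y\subseteq N^+(x)$ have size $d_x/10$. By \ref{E2}, the number of neighbours in $Y$ of a random open leaf at $x$ differs from $|Y|/2$ by $O(\eps)|Y|^2$ in mean square. So any $d_x/10$ of these leaves send at least $d_x^2/300$ edges to $Y$.

After the deletions and the removal of up to $d_x/100$ perfect matchings, the minimum degree is still at least $d_x/10$. There is also still an edge between any two sets of size $d_x/10$ on opposite sides. Hall's condition follows, so we can remove the matchings one by one.
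\end{proof}

We must prevent a copy from using the same vertex $y$ twice. Say that $\tau$ is \emph{crowded at $y$} if more than $\sqrt\beta d$ of its open leaves are at in-neighbours of $y$.

\begin{claim}\label{cl:permit}
For each $y$, we can declare some of the open leaves at in-neighbours of $y$ to be \emph{permitted for $y$} so that the following hold. At least $0.999d_x$ leaves are permitted at each in-neighbour $x$. If $\tau$ is not crowded at $y$, then all of its leaves at in-neighbours of $y$ are permitted. If $(\tau,y)$ is protected, then at most $\sqrt\beta d$ leaves of $\tau$ are permitted.
\end{claim}

\begin{proof}
In Case C, permit all the leaves and use \ref{E3}. In Case B2, we seek $0.999d$ leaves at each in-neighbour, with at most $\sqrt\beta d$ from each copy. Let $d(X,\tau)$ be the number of open leaves of $\tau$ at vertices of $X$. By the max-flow min-cut theorem, it suffices that
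\[
\sum_\tau\min\big(\sqrt\beta d,\,d(X,\tau)\big)\ge0.999d|X|
\]
for every set $X$ of in-neighbours of $y$. This holds by Lemma~\ref{lem:offsets}(ii). Finally, add all the leaves at in-neighbours of $y$ which belong to copies that are not crowded at $y$.
\end{proof}

Let $x(v)$ be the vertex at which the open leaf $v$ lies. By \ref{F4} and \ref{E1}, and as only $o(N)$ leaves of a copy are at vertices within distance $2b$ of $x$, we have
\begin{equation}\label{eq:codeg}
\sum_{v\text{ open in }\tau}|N^+(x)\cap N^+(x(v))|=O(\beta^3N^2)\qquad\text{for all $\tau$ and $x$.}
\end{equation}
In particular, $\tau$ is crowded at only $O(\beta^{3/2}N)$ vertices of $N^+(x)$. Delete from each $\Gamma_x$ the edges $vy$ with $v$ not permitted for $y$. This removes at most $d_x/1000$ edges at each vertex.

Now process the vertices $x$ in turn. Delete from $\Gamma_x$ each edge $vy$ such that the copy containing $v$ already uses $y$. If this removes more than $d_x/1000$ edges at some vertex, stop. Otherwise take $d_x/100$ disjoint perfect matchings from Claim~\ref{cl:Hall}, choose one uniformly at random, and embed the leaves at $x$ accordingly. Each edge is chosen with conditional probability $O(1/d)$.

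We show that very likely the process does not stop. Fix $x$ and $y\in N^+(x)$, and count the leaves at $x$ whose copy uses $y$ at an earlier step. By Claim~\ref{cl:permit}, the conditional probabilities that a given copy uses $y$ sum to $O(\sqrt\beta)$. So the conditional expectations of the increments of our count sum to $O(\sqrt\beta)d_x$. Next fix $x$ and $\tau$, and count the vertices of $N^+(x)$ that $\tau$ uses in this process. By \eqref{eq:codeg}, the conditional expectations here sum to $O(\beta)d_x$. In both counts each increment is at most $N^{1-20a}$. By Lemma~\ref{lem:mart}, very likely all these counts stay below $d_x/1000$.

So the process can be completed. It uses every edge of $H$ once and embeds every copy injectively. This completes the proof of Lemma~\ref{lem:cases}.\qed

\section{The extremal situation}\label{sec:extremal}

\begin{proof}[Proof of Lemma~\ref{lem:extremal}]
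We need $N+t$ copies of $T$, where $t\le N/1000$. Let $v$ be adjacent to $d\ge0.999n$ leaves, and let $T'$ be $T$ without these leaves. Then $k:=e(T')\le N/2000$. We also have $n\ge0.499N$ and
\begin{equation}\label{eq:size}
2n\le\frac{N(N-1)}{N+t}\le N-1-\frac t2 .
\end{equation}
Split $V(K_N)$ into a set $X$ of $t$ vertices and a set $U$, which we identify with $\Z_{N-t}$. Discard $\ell$ edges of length $\lfloor|U|/3\rfloor$ in $U$. We will place $v$ twice at each vertex of $X$, and once at each vertex of $U$.

By ($\dagger$), $T'$ has distinct offsets in $[0,N/300]$, with distinct edge differences and with $v$ at $0$. Embed all of its rotations in $U$.

Next, for each $x\in X$, greedily embed two copies of $T'$ on unused edges, with $v$ at $x$ and all their other vertices distinct and in $U$. While doing so, avoid any vertex of $U$ which has received, in this stage, vertices whose degrees sum to at least $N/1000$. At most $N/500$ vertices are avoided, and each vertex of $U$ gains degree at most $N/1000+k$. So there is always a choice.

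Orient the edges inside $X$ so that all out-degrees are at least $\lfloor(t-1)/2\rfloor$. Use the out-edges of $x$ as leaves of its first copy. By \eqref{eq:size}, $2n-\lfloor(t-1)/2\rfloor\le N-t$. Hence $x$ has enough unused edges to $U$ for all the remaining leaves of its two copies, and we choose the required number of them. Each chosen edge ending in one of the two copies goes to the other copy, and we share out the rest as needed.

It remains to add $d$ leaves at each $u\in U$. Give $u$ all of its unused edges to $X$, and all unused edges from $u$ to $u-c$ with $1\le c\le N/300$. These are valid leaves, and each $u$ still needs between $0.494N$ and $0.5N$ more.

The remaining edges lie in $U$ and have length more than $N/300$, so each is a valid leaf at either end. Their number equals the number of missing leaves, and each vertex of $U$ is joined by them to all but at most $N/100$ others. Apply Lemma~\ref{lem:orient} with all weights $1/2$ and $D=0.4N$. This orients the remaining edges so that each $u$ has exactly as many out-edges as it needs.
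\end{proof}

\section{Concluding remarks}

Theorem~\ref{main} determines, for large $N$, exactly when every tree of a given size decomposes $K_N$. We have not estimated how large $N$ must be, and our proof says nothing about small $N$, even for Ringel's original conjecture.

B\"ottcher, Hladk\'y, Piguet and Taraz~\cite{BHPT} proposed a version of Ringel's conjecture in which the trees may have different shapes and sizes. Our proof does not cover this. It uses $N$ copies of one tree in two places: to spread the cores evenly, and to give every vertex a supply of absorbing leaves. It would be interesting to know whether every family of trees, each with at most $N/2$ edges and with $\binom N2$ edges in total, decomposes $K_N$.

\end{document}
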